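\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\II}{\operatorname{II}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\RR}{\mathbb{R}}

\title{Analytic rigidity of the three-dimensional hemisphere without boundary convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact real-analytic three-manifold with sectional curvature at least one and unit round boundary is the hemisphere, with no sign condition on the second fundamental form. The smooth statement is known to be false. More generally, an analytic sphere in any Riemannian three-manifold is totally geodesic if its Gauss curvature nowhere exceeds the least ambient sectional curvature.
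\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $(M^n,g)$, $n\ge3$, be a compact connected Riemannian manifold whose boundary is isometric to the unit sphere $S^{n-1}$. The hemisphere rigidity problem asks which curvature conditions force $M$ to be $S^n_+$. Min-Oo conjectured that scalar curvature at least $n(n-1)$ and a totally geodesic boundary would suffice. Brendle, Marques and Neves~\cite{BMN} disproved this.

In \cite{HW}, Hang and Wang proved the implication
\begin{equation}\label{eq:HW}
 \Ric_g\ge(n-1)g,\qquad \II\ge0
 \quad\Longrightarrow\quad (M,g)\cong S^n_+ .
\end{equation}
Under the stronger bound $\Sec_g\ge1$, the Gauss equation already restricts $\II$, and one may ask whether convexity can be dropped altogether. Ge, Lai and Zhu~\cite{GLZ} recently showed that it can when $n\ge5$.

In dimension three the Gauss equation gives only $\det\II\le0$. It is shown in \cite{GLZ} that small multiples of Codazzi tensors on $S^2$ with nonpositive determinant occur as second fundamental forms of unit round boundaries with $\Sec_g\ge1$. Nonzero smooth tensors of this kind exist, by work of Panina~\cite{Panina} following Martinez-Maure~\cite{MM}. Rigidity therefore fails for smooth three-manifolds.

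By a theorem of Alexandrov~\cite{Alexandrov}, these nonzero tensors are never real-analytic. This does not decide the analytic rigidity problem, because in variable ambient curvature $\II$ need not be a Codazzi tensor. We settle that problem here.

\subsection{Main result}

For a surface $\Sigma$ immersed in a smooth Riemannian three-manifold, with unit normal $\nu$, we write $K$ for the Gauss curvature and $\II(X,Y)=g(\nabla_X\nu,Y)$. We call $\Sigma$ \emph{analytic} if it has a real-analytic atlas in which both fundamental forms are real-analytic. This is automatic when the ambient metric and the immersion are real-analytic.

\begin{theorem}\label{thm:main}
Let $(M^3,g)$ be compact and connected, with $\Sec_g\ge1$. Suppose that $\partial M$ is an analytic two-sphere with $K\le1$. Then $(M,g)$ is isometric to $S^3_+$. In particular, the hemisphere is the only compact connected real-analytic three-manifold with $\Sec_g\ge1$ and unit round boundary.
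\end{theorem}

This follows from a statement with no assumption on the ambient space. Let $\Sec_{\min}(x)$ be the least sectional curvature at the point $x$.

\begin{theorem}\label{thm:sphere}
Let $\Sigma$ be an analytic two-sphere immersed in a Riemannian three-manifold, possibly with boundary. If $K\le\Sec_{\min}$ at every point of $\Sigma$, then $\Sigma$ is totally geodesic.
\end{theorem}

\begin{remark}\label{rem:GMT}
When the ambient space is the round three-sphere, Theorem~\ref{thm:sphere} is due to G\'alvez, Mira and Tassi~\cite{GMT}, whose result contains both Alexandrov's theorem and Almgren's theorem on minimal spheres~\cite{Almgren}. We follow their overall plan, which goes back to Hopf: extend the principal directions across curves of umbilics, show that the remaining singularities have nonpositive index, and apply the Poincar\'e--Hopf theorem.

The local arguments differ. In constant curvature, $\II$ is locally a multiple of the Hessian of a function, and \cite{GMT} uses the level sets of its derivatives together with a theorem of Hartman and Nirenberg~\cite{HN}. In variable curvature there is in general no such function. We use instead the inequality $|d^\nabla\II|^2\le-\Lambda\det\II$, which forces the Codazzi equations to hold in the limit of certain anisotropic rescalings. Bounds on the Codazzi defect have been used before, for the Hopf differential by Eschenburg and Tribuzy~\cite{ET} and for Efimov's theorem in pinched curvature by Schlenker~\cite{Schlenker}.
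\end{remark}

\subsection{A consequence for closed manifolds}

Toponogov proved that a closed surface of curvature at least one containing a simple closed geodesic of length $2\pi$ is the unit sphere (see \cite{HW}). The following three-dimensional analogue involves only the intrinsic curvature of the submanifold.

\begin{proposition}\label{prop:closed}
Let $(N^3,g)$ be closed and connected, with $\Sec_g\ge1$. If $N$ contains an embedded analytic two-sphere $\Sigma$ with $K\le1$, then $N$ is the unit three-sphere and $\Sigma$ is an equator.
\end{proposition}

\subsection{Open problem}

One may ask whether mean convexity of the boundary can replace analyticity in Theorem~\ref{thm:main}. Our proof relies on finite orders of vanishing and does not answer this question.

\section{The Codazzi defect and the principal cross field}\label{sec:defect}

For a symmetric two-tensor $B$ on a Riemannian surface, put
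\[
 d^\nabla B(X,Y,Z)=(\nabla_XB)(Y,Z)-(\nabla_YB)(X,Z),
 \qquad
 |d^\nabla B|^2=\sum_{i=1}^2 d^\nabla B(e_1,e_2,e_i)^2,
\]
where $(e_1,e_2)$ is an orthonormal frame.

\begin{lemma}\label{lem:defect}
Under the hypotheses of Theorem~\ref{thm:sphere}, there is a constant $\Lambda>0$ such that $B=\II$ satisfies
\begin{equation}\label{eq:defect}
 |d^\nabla B|^2\le-\Lambda\det B .
\end{equation}
\end{lemma}

\begin{proof}
A global unit normal exists because $\Sigma$ is simply connected. Let $\mathcal R$ be the ambient curvature operator. In dimension three every bivector is decomposable, so $\mathcal R-\Sec_{\min}I$ is positive semidefinite. The Codazzi equation and the Cauchy--Schwarz inequality for this operator give
\[
 d^\nabla\II(e_1,e_2,e_i)^2
 =\langle\mathcal R(e_1\wedge e_2),e_i\wedge\nu\rangle^2
 \le\bigl(\Sec(T\Sigma)-\Sec_{\min}\bigr)\bigl(\Sec(e_i,\nu)-\Sec_{\min}\bigr).
\]
The last factor is bounded on $\Sigma$. By the Gauss equation,
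\[
 0\le\Sec(T\Sigma)-\Sec_{\min}=K-\Sec_{\min}-\det\II\le-\det\II .\qedhere
\]
\end{proof}

From now on, $\Sigma$ is a connected oriented real-analytic Riemannian surface, and $B\not\equiv0$ is a real-analytic symmetric two-tensor satisfying \eqref{eq:defect}. In particular $\det B\le0$.

In analytic coordinates centred at a point $o$, write
\[
 B=\begin{pmatrix}a&b\\ b&c\end{pmatrix}=\varphi\widetilde B,
 \qquad
 \widetilde B=\begin{pmatrix}\tilde a&\tilde b\\ \tilde b&\tilde c\end{pmatrix},
\]
where $\varphi$ is a greatest common divisor of $a,b,c$ in the ring of convergent power series. Germs in two variables without a common factor have at most an isolated common zero. Thus $\widetilde B\ne0$ on a punctured neighbourhood of $o$. By continuity $\det\widetilde B\le0$, so $\widetilde B$ has distinct eigenvalues wherever it is nonzero.

The unordered pair of eigenlines of $B$ therefore extends continuously to the complement of a discrete set, namely the set of points $o$ with $\widetilde B(o)=0$. We call this extension the \emph{principal cross field}. Its index $\ind(o)$ is the total rotation of an eigenline along a small loop around $o$, divided by $2\pi$. The fourth tensor power of a unit eigenvector is a well-defined section of the complex line bundle $(T\Sigma)^{\otimes4}$. If $\Sigma$ is closed, the Poincar\'e--Hopf theorem for this bundle gives
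\begin{equation}\label{eq:PH}
 \sum_o\ind(o)=\chi(\Sigma).
\end{equation}

\begin{theorem}\label{thm:index}
Every singular point of the principal cross field has nonpositive index.
\end{theorem}

The proof occupies the next three sections. We fix a singular point $o$ and work in a sufficiently small neighbourhood of it. The letter $C$ denotes positive constants.

\section{Adapted coordinates}\label{sec:coords}

Identify a neighbourhood of $o$ with an open subset of $T_o\Sigma$ by the exponential map, and let $(x,y)$ be any linear coordinates there. Since $|\det B|\le C|B|^2$ and the Christoffel symbols are bounded, \eqref{eq:defect} implies
\begin{equation}\label{eq:rough}
 |a_y-b_x|+|b_y-c_x|\le C|B| .
\end{equation}

\begin{lemma}\label{lem:direction}
For every vector $\xi\in\RR^2$ outside a finite union of lines, $|B|\le C|B\xi|$ near the origin.
\end{lemma}

\begin{proof}
We use resolution of singularities in the plane (see, for example, \cite{BM}). After finitely many point blow-ups over the origin, with proper composite $\Pi$, the map $[\widetilde B]$ lifts to an analytic map $F$ into the projective plane of symmetric matrices. The set $E=\Pi^{-1}(0)$ is a finite union of analytic circles.

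We claim that $F(E)$ contains only finitely many classes of singular matrices. Otherwise, on one of these circles, $F$ is nonconstant and everywhere singular. Near a generic point of that circle, choose coordinates $(s,t)$ in which it is $\{s=0\}$. We then have analytic expansions
\[
 \Pi=s^p\bigl(T(t)+O(s)\bigr),\qquad
 B\circ\Pi=s^q\bigl(S(t)+O(s)\bigr),\qquad S=\mu\,ee^{\mathsf T}.
\]
Here $p\ge1$, $q\ge0$, $e(t)$ is a Euclidean unit vector, and $T$, $\mu$, $e'$ are nonzero.

Pull back the two-forms $d(a\,dx+b\,dy)$ and $d(b\,dx+c\,dy)$. Their coefficients form the vector
\[
 \partial_s(B\circ\Pi)\,\partial_t\Pi-\partial_t(B\circ\Pi)\,\partial_s\Pi
 =s^{p+q-1}\bigl(qST'-pS'T\bigr)+O(s^{p+q}).
\]
The Jacobian of $\Pi$ is $O(s^{2p-1})$, so by \eqref{eq:rough} this vector is $O(s^{2p+q-1})$. Hence
\[
 qST'=pS'T .
\]
The scalar product with $e'$ gives $e\cdot T\equiv0$, and consequently $e\cdot T'=-e'\cdot T$. The scalar product with $e$ then gives $(p+q)\,e'\cdot T=0$. Thus $T=0$, a contradiction which proves the claim.

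If $\xi$ avoids the kernels of these finitely many matrices, the continuous function $|F\xi|/|F|$ is positive on $E$. Since $\Pi$ is proper, $|\widetilde B\xi|/|\widetilde B|$ is bounded below near the origin.
\end{proof}

Let $m-1\ge1$ be the order of vanishing of $B$ at $o$. By \eqref{eq:rough}, the lowest-order part of $B$ is the Hessian of a nonzero homogeneous polynomial $h_0$ of degree $m+1$. Choose $\xi$ as in Lemma~\ref{lem:direction} with $h_0(\xi)\ne0$, and choose $\eta\ne0$ in the kernel of the differential of $h_0$ at $\xi$. These vectors are independent by Euler's identity.

We use the coordinates $(x,y)\mapsto\exp_o(x\xi+y\eta)$ from now on. After multiplying $B$ by a nonzero constant,
\begin{equation}\label{eq:normal}
 \partial_xh_0(x,0)=x^m,\qquad \partial_yh_0(x,0)=0 .
\end{equation}
Lemma~\ref{lem:direction} says that $|c|\le C(|a|+|b|)$. Therefore
\begin{equation}\label{eq:first}
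 |a_y-b_x|\le C(|a|+|b|).
\end{equation}
For the other Codazzi equation we use the full strength of \eqref{eq:defect}. We have
\[
 d^\nabla B(\partial_x,\partial_y,\partial_y)
 =c_x-b_y+\Gamma^x_{yy}\,a+(\Gamma^y_{yy}-\Gamma^x_{xy})\,b-\Gamma^y_{xy}\,c .
\]
The $y$-axis is a geodesic, so $\Gamma^x_{yy}=O(|x|)$. Hence
\begin{equation}\label{eq:second}
 |c_x-b_y|\le C\bigl(|x||a|+|b|+|c|+\sqrt{|ac|}\bigr).
\end{equation}

Finally, the index can be read from the first row of $\widetilde B$. By continuity $|\tilde c|\le C(|\tilde a|+|\tilde b|)$, so $(\tilde a,\tilde b)\ne0$ away from the origin. We have
\begin{equation}\label{eq:wind}
 2\ind(o)=\wind(\tilde a-\tilde c+2i\tilde b)=\wind(\tilde a+i\tilde b),
\end{equation}
where $\wind$ is the winding number along a small counterclockwise loop. For the first equality, deform the metric to $dx^2+dy^2$; the eigenvalues remain distinct throughout. For the second, use the homotopy $\tilde a-t\tilde c+i(1+t)\tilde b$, $0\le t\le1$. At a zero we would have $\tilde b=0$ and $\tilde a^2=t\tilde a\tilde c\le0$, which is impossible.

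\section{A sign condition at points of positive index}\label{sec:sign}

By \eqref{eq:normal}, the zero set of $a$ lies in a cone $|x|\le L|y|$. Outside this cone, $a$ has the sign of $x^{m-1}$. For small $y>0$ the zero set consists of finitely many branches, possibly none,
\[
 x_1(y)<\dots<x_r(y),
\]
each given by a convergent Puiseux series.

Let $\alpha_0,\dots,\alpha_r\in\{\pm1\}$ be the signs of $a$ on the complementary intervals, from left to right. Thus $\alpha_0=(-1)^{m-1}$ and $\alpha_r=1$. Let $\sigma_i\in\{-1,0,1\}$ be the sign of $yb$ on the $i$th branch, which is constant for small $y$. Put
\[
 \sigma_0=-\alpha_0,\qquad \sigma_{r+1}=\alpha_r .
\]

\begin{lemma}\label{lem:monotone}
For $0\le i\le r$, we have $\alpha_i(\sigma_{i+1}-\sigma_i)\ge0$.
\end{lemma}

\begin{proof}
The cases $i=0$ and $i=r$ follow from the definitions. For the others, the argument below applies equally to $-B$, so we may suppose that $\alpha_i=1$. If the inequality fails, then $b\ge0$ on the branch $x_i$ and $b\le0$ on the branch $x_{i+1}$.

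For a Puiseux arc $z(y)$ with $x_i\le z\le x_{i+1}$, set
\[
 A_z(y)=\int_{x_i(y)}^{z(y)}a\,dx,\qquad
 A=A_{x_{i+1}},\qquad
 J(y)=\int_{x_i(y)}^{x_{i+1}(y)}(|a|+|b|)\,dx .
\]
Then $0\le A_z\le A$ and $A>0$. Each $A_z$ is a Puiseux series tending to zero, so $0\le yA_z'\le CA_z$ for small $y$, with $C$ depending on $z$. Also $|z'|\le L+1$ for small $y$. By \eqref{eq:first},
\begin{equation}\label{eq:Aprime}
 A_z'=a(z,y)z'+b(z,y)-b(x_i,y)+O(J).
\end{equation}
Taking $z=x_{i+1}$ and using the assumed signs, we find
\begin{equation}\label{eq:Abound}
 0\le A'\le CJ,\qquad 0\le b(x_i,y)\le CJ .
\end{equation}

Now put
\[
 \beta(y)=\max_{x_i(y)\le x\le x_{i+1}(y)}\bigl(|b|-(L+1)a\bigr)\ge0,
\]
so that $J\le(L+2)A+2Ly\beta$. The maximum is attained at an endpoint, or at a zero of one of the functions $\pm b_x-(L+1)a_x$ which is not identically zero. These candidates form finitely many Puiseux arcs, and the corresponding values are Puiseux series. Hence a single arc $z$ attains the maximum for all small $y$. For this arc, \eqref{eq:Aprime} and \eqref{eq:Abound} give
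\[
 \beta\le|a(z,y)z'+b(z,y)|\le A_z'+CJ .
\]
It follows that $J\le CA+CyJ$, and so $J\le CA$ for small $y$. Then \eqref{eq:Abound} gives $A'\le CA$. This is impossible for a positive function tending to zero as $y\downarrow0$.
\end{proof}

\begin{lemma}\label{lem:sign}
If $\ind(o)>0$, then $m$ is even and
\begin{equation}\label{eq:sign}
 yb>0\quad\text{at every zero of $a$ in a punctured neighbourhood of the origin.}
\end{equation}
\end{lemma}

\begin{proof}
We first identify the branches on which $\tilde a$ vanishes. If $\sigma_i\ne0$, then $\varphi\ne0$ on the $i$th branch, so $\tilde a=0$ there. If $\sigma_i=0$, then $\varphi$ vanishes on the branch. Near a generic point of it, write $\varphi=(x-x_i(y))^k\psi$ with $k\ge1$ and $\psi\ne0$. Then
\[
 a_y-b_x=-k(x-x_i)^{k-1}\psi\,(\tilde a x_i'+\tilde b)+O(|x-x_i|^k).
\]
By \eqref{eq:first}, $\tilde ax_i'+\tilde b=0$ along the branch. Since $(\tilde a,\tilde b)\ne0$, we conclude that $\tilde a\ne0$ there.

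Twice the winding number of $\tilde a+i\tilde b$ is its signed number of crossings of the imaginary axis. A crossing counts positively when $\tilde a/\tilde b$ passes from positive to negative values. We count crossings along the boundary of the rectangle $|x|\le(L+1)\delta$, $|y|\le\delta$, for small $\delta$. There are none on the vertical sides. The upper side is traversed from right to left, and contributes
\[
 \frac12\sum_{i=1}^r\sigma_i(\alpha_i-\alpha_{i-1})=1-\frac{V_+}2,
 \qquad
 V_+:=\sum_{i=0}^r\alpha_i(\sigma_{i+1}-\sigma_i).
\]
By Lemma~\ref{lem:monotone}, $V_+=\sum_i|\sigma_{i+1}-\sigma_i|$.

The reflection $y\mapsto-y$ preserves $a$, $yb$ and \eqref{eq:first}. The lower side therefore contributes $1-V_-/2$, where $V_-\ge0$ is defined in the same way from the branches in $y<0$. By \eqref{eq:wind},
\[
 2\ind(o)=1-\frac{V_++V_-}{4}.
\]
The left-hand side is an integer. If it is positive, then $V_+=V_-=0$. In both half-planes every $\sigma_i$ then equals $\sigma_{r+1}=1$. This gives \eqref{eq:sign}, and $\sigma_0=(-1)^m=1$ shows that $m$ is even.
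\end{proof}

\section{A weighted blow-up}\label{sec:blowup}

We shall rule out \eqref{eq:sign} by rescaling $B$ until it becomes the Hessian of a polynomial. The following lemma describes the possible limits.

\begin{lemma}\label{lem:poly}
Let $\kappa\ge1$, let $m\ge2$ be even, and put $D=\kappa(m+1)$. Let $h$ be a polynomial with $h(\tau^\kappa x,\tau y)=\tau^Dh(x,y)$ for $\tau>0$. Suppose that
\[
 h_{xx}h_{yy}\le h_{xy}^2,\qquad h_x\ge0,\qquad h_x(x,0)=x^m,\qquad h_y(x,0)=0 .
\]
Then $h$ is independent of $y$.
\end{lemma}

\begin{proof}
Write $W=h_x$ and $U=h_y$. On $\{W>0\}$ define
\[
 Q=\frac{U}{W^{\gamma}},\qquad
 \gamma=\frac{D-1}{\kappa m}=1+\frac{\kappa-1}{\kappa m}.
\]
The function $Q$ is invariant under the weighted dilations and vanishes at $(\pm1,0)$. Hence $Q(x,1)\to0$ as $x\to\pm\infty$. Euler's identities $\kappa xW_x+yW_y=\kappa mW$ and $\kappa xU_x+yU_y=(D-1)U$ give
\[
 \kappa m\,(WU_x-\gamma UW_x)=y\,(h_{xy}^2-h_{xx}h_{yy}).
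\]
We now restrict to the line $y=1$. There $Q$ is nondecreasing on every interval where $W>0$. In particular, it cannot tend to the same infinite limit from both sides of a zero of $W$.

Let $x_0$ be such a zero. Its order $j$ is even and at most $m$, so $j(\gamma-1)<1$. Euler's identity for $h$ gives
\[
 Q=\frac{D\,h}{W^\gamma}-\frac{\kappa x}{W^{\gamma-1}} .
\]
If $h(x_0,1)\ne0$, the first term dominates and has the same infinite limit from both sides, which we have excluded. Thus $h(\cdot,1)$ vanishes at $x_0$ to order $j+1>j\gamma$, and the first term tends to zero.

If $\kappa=1$, the second term is continuous. If $\kappa>1$ and $x_0\ne0$, it has the same infinite limit from both sides, which is again excluded. If $\kappa>1$ and $x_0=0$, it tends to zero because $j(\gamma-1)<1$.

Therefore $Q(\cdot,1)$ extends to a continuous nondecreasing function on $\RR$ with limit zero at both ends. It vanishes identically. By homogeneity the polynomial $U$ vanishes for $y>0$, and hence everywhere.
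\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Suppose that $\ind(o)>0$, so that Lemma~\ref{lem:sign} applies. Define
\[
 w(x,y)=\int_0^xa(s,y)\,ds+\int_0^yb(0,s)\,ds=\sum_{i,j}w_{ij}x^iy^j .
\]
The lowest-order part of $w$ is $\partial_xh_0$, of degree $m$. If $x^m$ divided $w$, then $a$ and $b$ would both vanish on the $y$-axis, contrary to \eqref{eq:sign}. We may therefore set
\[
 \kappa=\min\Bigl\{\frac{j}{m-i}:\ i<m,\ w_{ij}\ne0\Bigr\}\ge1,
 \qquad
 W=\sum_{\kappa i+j=\kappa m}w_{ij}x^iy^j .
\]
The polynomial $W$ is monic of degree $m$ in $x$, and
\begin{equation}\label{eq:nontrivial}
 W\ne x^m .
\end{equation}
A monomial $x^iy$ can occur in $W$ only if $\kappa=1$, in which case $W=\partial_xh_0$. Hence \eqref{eq:normal} gives $W_y(x,0)=0$.

For $0<\tau<1$ put
\[
 a_\tau=\tau^{\kappa-\kappa m}a,\qquad
 b_\tau=\tau^{1-\kappa m}b,\qquad
 c_\tau=\tau^{2-\kappa-\kappa m}c,
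\]
with the right-hand sides evaluated at $(\tau^\kappa x,\tau y)$. Then $a_\tau c_\tau\le b_\tau^2$. On any fixed compact set and for small $\tau$, inequalities \eqref{eq:first} and \eqref{eq:second} give
\begin{align}
 |\partial_ya_\tau-\partial_xb_\tau|
 &\le C\bigl(\tau|a_\tau|+\tau^\kappa|b_\tau|\bigr),
 \label{eq:firsttau}\\
 |\partial_xc_\tau-\partial_yb_\tau|
 &\le C\bigl(\tau^2|a_\tau|+\tau|b_\tau|+\tau^\kappa|c_\tau|+\tau\sqrt{|a_\tau c_\tau|}\bigr)\notag\\
 &\le C\tau\bigl(|a_\tau|+|b_\tau|+|c_\tau|\bigr).
 \label{eq:secondtau}
\end{align}

All limits below are taken in $C^\infty_{\mathrm{loc}}(\RR^2)$ as $\tau\to0$. By the choice of $\kappa$,
\[
 a_\tau\to W_x,\qquad b_\tau(0,y)\to W_y(0,y).
\]
The power series expansions show that each of $b_\tau$ and $c_\tau$ either converges to a polynomial, or converges to a nonzero polynomial after multiplication by $\tau^\lambda$ for some $\lambda>0$. We exclude the second possibility in both cases.

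If $\tau^\lambda b_\tau\to P\ne0$, then \eqref{eq:firsttau} gives $P_x=0$, while $P(0,y)=0$. This is a contradiction. Thus $b_\tau$ converges, and by \eqref{eq:firsttau} its limit is $W_y$.

If $\tau^\lambda c_\tau\to P\ne0$, then \eqref{eq:secondtau} gives $P=P(y)$. Since $W_x$ has odd degree in $x$, there is a point where $W_xP>0$. At that point $a_\tau c_\tau\to+\infty$, contradicting $a_\tau c_\tau\le b_\tau^2$. Thus $c_\tau$ converges to a polynomial $\bar c$. It is weighted homogeneous of degree $\kappa(m+1)-2$, possibly zero, and $\bar c_x=W_{yy}$ by \eqref{eq:secondtau}.

Set
\[
 h(x,y)=\int_0^xW(s,y)\,ds+\int_0^y(y-s)\,\bar c(0,s)\,ds .
\]
This polynomial is weighted homogeneous of degree $\kappa(m+1)$. Its second derivatives are $W_x$, $W_y$ and $\bar c$, so $h_{xx}h_{yy}\le h_{xy}^2$. Moreover $h_x=W$, $h_x(x,0)=x^m$ and $h_y(x,0)=0$.

It remains to check that $W\ge0$. Otherwise, since $m$ is even, $W(\cdot,y_0)$ has a negative minimum at some $x_0$, with $y_0=1$ or $y_0=-1$. The derivative $W_x(\cdot,y_0)$ changes sign at $x_0$, so $a_\tau(\cdot,y_0)$ has zeros $x_\tau\to x_0$. By Euler's identity,
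\[
 y_0\,b_\tau(x_\tau,y_0)\longrightarrow y_0W_y(x_0,y_0)=\kappa m\,W(x_0,y_0)<0,
\]
contrary to \eqref{eq:sign}.

Lemma~\ref{lem:poly} now gives $W=x^m$, contradicting \eqref{eq:nontrivial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
By Lemma~\ref{lem:defect}, $\II$ satisfies \eqref{eq:defect}. If $\II\not\equiv0$, then Theorem~\ref{thm:index} and \eqref{eq:PH} give $2=\chi(S^2)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On $\partial M$ we have $K\le1\le\Sec_{\min}$, so $\II=0$ by Theorem~\ref{thm:sphere}. The Gauss equation then gives $K\ge1$. Hence $K\equiv1$, and $\partial M$ is isometric to the unit sphere. Since $\Ric_g\ge2g$, the theorem of Hang and Wang \eqref{eq:HW} shows that $(M,g)$ is the hemisphere.
\end{proof}

\begin{remark}\label{rem:where}
Apart from the sign of $\det B$, the precise form of \eqref{eq:defect} is needed only for \eqref{eq:second}. The cruder bound \eqref{eq:rough} would produce the term $\tau^{2-\kappa}|a_\tau|$ in \eqref{eq:secondtau}, which does not tend to zero when $\kappa\ge2$. The square root of the determinant gives a factor $\tau$ for every weight $\kappa$.
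\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:closed}]
The sphere $\Sigma$ is two-sided, and $H^1(N;\mathbb Z)=0$ by Myers' theorem. Hence $\Sigma$ separates $N$ into two compact connected manifolds with boundary $\Sigma$. Both are hemispheres by Theorem~\ref{thm:main}. Thus $N$ is simply connected and has constant curvature one, and $\Sigma$ is totally geodesic.
\end{proof}

\section*{AI usage disclosure}

The proofs and the text of this paper were produced by an AI system. They have not been independently refereed.

\end{document}
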